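\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\A{{\mathcal{A}}}
\def\Rel{{\mathcal{R}}}

\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title[Infinite hierarchy over small subgroups]{Infinite hierarchy over small subgroups for a finitely presented group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In \cite{BF}, Bestvina and Feighn bounded the complexity of splittings of a finitely presented group over small subgroups. We show that their theorem has no analog for hierarchies. We construct a finitely presented group $G$ which is an HNN extension of a subgroup $G_1 \cong G$ with finitely generated solvable associated subgroups, and such that $G_1$ is elliptic in every splitting of $G$ over small subgroups. It follows that $G$ is not strongly accessible over solvable, amenable, or small subgroups. This contrasts with the finiteness results for slender edge groups obtained in \cite{LT}.
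\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

In \cite{Dunwoody:1985}, Dunwoody proved that a finitely presented group cannot be split over finite subgroups indefinitely. Later Bestvina and Feighn \cite{BF} bounded the size of reduced splittings of such a group over arbitrary {\em small} subgroups, that is, subgroups containing no non-abelian free group. Finite presentability is essential in these results. Dunwoody found a finitely generated inaccessible group in \cite{Dunwoody:1993}, and Dunwoody and Jones \cite{DJ} found a finitely generated group which is a non-trivial amalgam of a copy of itself with another group over $\Z$.

The theorem of Bestvina and Feighn concerns one graph of groups at a time. However, a vertex group may have splittings in which the incident edge groups are not elliptic, and these do not refine the original decomposition. Splitting the vertex groups, then their vertex groups, and so on, one obtains a {\em hierarchy}. Can this process always be completed in finitely many steps if the initial group is finitely presented? This is the problem of {\em strong accessibility}.

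For finite and two-ended edge groups a positive answer was conjectured by Swarup (see \cite{Bestvina}). Delzant and Potyagailo \cite{DP} treated ``elementary'' families of small subgroups, which satisfy a malnormality condition. Louder and Touikan \cite{LT} found a gap in that argument and recovered its conclusion under additional assumptions. They also proved that the JSJ hierarchy of a finitely presented group over {\em slender} subgroups (those in which every subgroup is finitely generated) is finite, provided that no slender subgroup maps onto the infinite dihedral group and a certain ascending chain condition holds. As they point out, their method applies only to these two kinds of edge groups. For small subgroups, which is the generality of the Bestvina--Feighn theorem, the problem has to our knowledge remained open. We solve it in the negative, and solvable edge groups turn out to be enough.

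\smallskip

To state the result we fix some terminology (more details are given in Section \ref{sec:prelim}).

Let $\A$ be a class of groups closed under isomorphisms and taking subgroups. A {\em hierarchy} of a group $G$ over $\A$ is a rooted tree of subgroups with root $G$, in which the children of every non-terminal group are the vertex groups of one of its non-trivial splittings over $\A$. A hierarchy is {\em complete} if each of its terminal groups either belongs to $\A$ or has no non-trivial splitting over $\A$. We call $G$ {\em strongly accessible over $\A$} if it has at least one finite complete hierarchy over $\A$.

\smallskip

{\bf Theorem \ref{th:main}.} {\em There exist a finitely presented group $G$ and a chain of subgroups
$$G = G_0 > G_1 > G_2 > \cdots,$$
all isomorphic to $G$, such that for every $k \geqslant 0$
\begin{enumerate}
\item[(a)] $G_k$ is an HNN extension of $G_{k+1}$ with one stable letter, whose associated subgroups are finitely generated, torsion-free, and solvable,
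\item[(b)] whenever $G_k$ acts on a tree with small edge stabilizers, $G_{k+1}$ fixes a vertex.
\end{enumerate}
Moreover, $G$ is not strongly accessible over any class $\A$ of small groups which contains all solvable groups.}

\smallskip

In particular, $G$ is isomorphic to the vertex group of its own JSJ decomposition over small subgroups (Corollary \ref{cor:jsj}). So its JSJ hierarchy is infinite, although every group in it is finitely presented. The edge groups in our example are not slender, so it does not decide Swarup's conjecture, or whether the assumptions of \cite{LT} can be dropped in the slender case.

Property (a) alone is easy to achieve. The free group $F(a,b)$ is an HNN extension, with cyclic associated subgroups, of its free subgroup $\langle b^{-1} a, b a^{-1} \rangle$, and this can be iterated. But $F(a,b)$ also has free splittings, which end the hierarchy at once. We keep this cyclic splitting as a pattern and add relations which rule out the other ones. They force the length function of any action with small edge stabilizers to be additive on the two products
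$$a = b \cdot (b^{-1} a), \qquad b = (b a^{-1}) \cdot a,$$
so that $b^{-1} a$ and $b a^{-1}$ have length zero. The main point is to find finitely many such relations which reproduce themselves in the vertex group. We read them off from an action of $F(a,b)$ on a non-Archimedean ordered field.

Two ingredients of the construction are classical. The action comes from the symmetric piecewise linear Lorenz map, whose period-doubling renormalization (the Thue--Morse substitution) squares the slope, see \cite{Parry}; we take the slope infinitely close to $1$. The use of one-sided conjugation relations to deduce infinitely many relations from finitely many goes back to the work of Baumslag \cite{Baumslag} and of Bieri and Strebel \cite{BS} on metabelian groups.

\section{Preliminaries}
\label{sec:prelim}

This section collects the facts on trees that we need (see \cite{Serre} and \cite{GL}) and describes the action mentioned above.

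\subsection{Splittings and property FA}
\label{subs:trees}

All trees are simplicial and all actions on them are without inversions. A {\em splitting} of a group $L$ over $\A$ is an action of $L$ on a tree with finitely many orbits of edges and with edge stabilizers in $\A$. Its {\em vertex groups} are the stabilizers of representatives of the orbits of vertices. A subgroup is {\em elliptic} if it fixes a vertex, and the splitting is {\em non-trivial} if $L$ is not elliptic. Observe that if the edge stabilizers are small, then a subgroup which is not small fixes at most one vertex.

\begin{lemma}
\label{le:splits}
Let $L$ act on a tree with edge stabilizers in $\A$, and let $H \leqslant L$ be a finitely generated subgroup which fixes exactly one vertex $o$. If $L$ does not fix $o$, then $L$ has a non-trivial splitting over $\A$.
\end{lemma}
\begin{proof}
Take $g \in L$ with $g o \neq o$. The finitely generated group $\langle H, g H g^{-1} \rangle$ fixes no vertex, so it contains a hyperbolic element $f$ (see \cite[I.6.5]{Serre}). Choose an edge on the axis of $f$ and collapse all edges outside its $L$-orbit. The resulting tree has one orbit of edges, its edge stabilizers belong to $\A$, and $f$ is still hyperbolic on it.
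\end{proof}

A group has {\em property FA} if it fixes a vertex whenever it acts on a tree. This property passes to quotients.

\begin{lemma}
\label{le:embedding}
Every finitely generated recursively presented group embeds into a finitely presented group with property FA.
\end{lemma}
\begin{proof}
By Higman's theorem \cite{Higman}, the group embeds into a finitely presented group $H_0 = \langle h_1, \ldots, h_m \mid r_1, \ldots, r_n \rangle$. The triangle group $\Delta = \langle p, q \mid p^2, q^3, (pq)^7 \rangle$ has property FA (see \cite[I.6]{Serre}), and every countable group embeds into a quotient of $\Delta$ (see \cite{Neumann} or \cite{Olshanskii}). Embed $H_0$ into a quotient $\overline{\Delta}$ and choose preimages $d_i \in \Delta$ of the elements $h_i$. Let $H$ be obtained from $\Delta$ by adding the relators $r_j(d_1, \ldots, d_m)$. Then $H$ is finitely presented and has property FA. The embedding $H_0 \to \overline{\Delta}$ factors through $H$, so $H_0$ embeds into $H$.
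\end{proof}

\subsection{An action on an ordered field}
\label{subs:field}

Let $\lambda$ be a variable and let
$$\Lambda = \bigcup_{n \geqslant 0} \Q\big(\lambda^{1/2^n}\big).$$
Viewed as a real function of $\lambda$, a non-zero element of $\Lambda$ has constant sign on some interval $(1, 1 + \varepsilon)$. This sign makes $\Lambda$ an ordered field, in which $\lambda - 1$ is a positive infinitesimal. The field operations and the order are computable. Indeed, a non-zero rational function of $\mu = \lambda^{1/2^n}$ can be written as $(\mu - 1)^k f(\mu)$ with $f(1)$ finite and non-zero, and its sign is that of $f(1)$.

The substitution $\lambda \mapsto \lambda^2$ defines an order-preserving automorphism $\sigma$ of $\Lambda$. Let $W$ be the group generated by the following three increasing bijections of $\Lambda$:
$$\alpha(\xi) = \lambda \xi + 1, \qquad \beta(\xi) = \lambda^{-1}(\xi + 1), \qquad \rho(\xi) = (\lambda - 1)\, \sigma(\xi).$$

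\begin{lemma}
\label{le:W}
The group $W$ is torsion-free and solvable, and its word problem is decidable. Moreover,
$$\rho \alpha \rho^{-1} = \beta^{-1} \alpha, \qquad \rho \beta \rho^{-1} = \beta \alpha^{-1}.$$
\end{lemma}
\begin{proof}
The maps $\xi \mapsto p\, \sigma^n(\xi) + q$, where $n \in \Z$, $p, q \in \Lambda$, and $p > 0$, form a group containing $W$. It has a normal series whose quotients are the torsion-free abelian groups $\Z$, $(\Lambda_{>0}, \cdot)$, and $(\Lambda, +)$. The triple $(n, p, q)$ is determined by the map and can be computed from a word in $\alpha, \beta, \rho$. This proves the first assertion.

Next, both $\rho \alpha$ and $\beta^{-1} \alpha \rho$ send $\xi$ to $\lambda^2 \rho(\xi) + \lambda - 1$, while both $\rho \beta$ and $\beta \alpha^{-1} \rho$ send $\xi$ to $\lambda^{-2}(\rho(\xi) + \lambda - 1)$.
\end{proof}

We call $g \in W$ {\em positive} if $g(0) > 0$, or equivalently $g^{-1}(0) < 0$. A product of positive elements is positive. Since $\rho(0) = 0$, conjugation by $\rho$ preserves positivity.

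Let $F$ be the free group with basis $\{a, b\}$, and let $w \mapsto \bar w$ be the homomorphism $F \to W$ with $\bar a = \alpha$ and $\bar b = \beta$. We call $w \in F$ {\em positive} if $\bar w$ is positive (this is not a condition on the exponents in $w$). Put
$$u = a^2 b^{-1}, \qquad v = a^{-1} b^2,$$
$$a_1 = b^{-1} a, \qquad b_1 = b a^{-1}, \qquad u_1 = a_1^2 b_1^{-1}, \qquad v_1 = a_1^{-1} b_1^2.$$
The elements $a_1$ and $b_1$ do not commute, so they freely generate a subgroup $F_1$ of $F$. Since $\{a, a_1\}$ is a basis of $F$, we have the presentation
\begin{equation}
\label{eq:F}
F = \langle a_1, b_1, a \mid a a_1 a^{-1} = b_1^{-1} \rangle.
\end{equation}
By Lemma \ref{le:W},
\begin{equation}
\label{eq:rho}
\bar w_1 = \rho\, \bar w\, \rho^{-1} \quad \text{for } w \in \{a, b, u, v\}.
\end{equation}

\begin{lemma}
\label{le:words}
The elements $a, b, u, v, a_1, b_1, u_1, v_1$ are positive, and in $F$ we have
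\begin{align}
a &= b \cdot a_1, & a &= u \cdot b_1, & u &= (b_1 b) \cdot u_1, \label{eq:left} \\
b &= b_1 \cdot a, & b &= a_1 \cdot v, & v &= v_1 \cdot (a a_1). \label{eq:right}
\end{align}
\end{lemma}
\begin{proof}
We compute
$$\bar a(0) = 1, \quad \bar b(0) = \lambda^{-1}, \quad \bar u(0) = 1 + \lambda - \lambda^2, \quad \bar v(0) = \lambda^{-3}(1 + \lambda - \lambda^2).$$
All four functions take the value $1$ at $\lambda = 1$, so $a, b, u, v$ are positive. The other four elements are positive by \eqref{eq:rho}. The identities are checked by free reduction, using
$$b_1 b = b a^{-1} b, \quad u_1 = b^{-1} a b^{-1} a^2 b^{-1}, \quad v_1 = a^{-1} b^2 a^{-1} b a^{-1}, \quad a a_1 = a b^{-1} a$$
for the last column.
\end{proof}

\section{A finitely presented group which is not strongly accessible}
\label{sec:construction}

The group $G$ will be a quotient of $H * F$ for a suitable finitely presented group $H$ containing $W$. We construct $H$ first.

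\subsection{Auxiliary result}
\label{subs:auxiliary}

We need two finitely generated solvable subgroups $A^+$ and $A^-$ of $H$, which are compressed by positive elements of $W$ and by their inverses, respectively. Together they should generate a group which is not small, but which becomes solvable once $A^-$ is compressed. The precise statement is Proposition \ref{pr:H} below.

Let $\Omega \subseteq \Lambda$ be the $W$-orbit of $0$. For $\xi \in \Omega$, let $e_\xi : \Omega \to \{0, 1\}$ be the characteristic function of $\{\eta \in \Omega \mid \eta \geqslant \xi\}$. Let $C$ be the $\Z[\frac12]$-span of these functions and the constant function $1$. Since $e_\xi e_\eta = e_{\max\{\xi, \eta\}}$, it is a commutative ring, and $W$ acts on it by ring automorphisms so that $g \cdot e_\xi = e_{g(\xi)}$. The set $\Omega$ has no least element, because $g \alpha^{-1}(0) < g(0)$ for every $g \in W$. Hence $1$ and the functions $e_\xi$ form a basis of $C$.

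Let $R$ be the skew group ring of $W$ over $C$. Its elements are the finite formal sums $\sum_{g \in W} f_g\, g$ with $f_g \in C$, and multiplication is given by
$$(f g)(f' g') = f\, (g \cdot f')\; g g'.$$
Thus $g e_\xi = e_{g(\xi)} g$ in $R$, and therefore
\begin{equation}
\label{eq:translate}
g\, e_\xi R = e_{g(\xi)} R, \qquad g\, (1 - e_\xi) R = (1 - e_{g(\xi)}) R.
\end{equation}
If $\xi \leqslant \eta$, then $e_\eta = e_\xi e_\eta$ and $1 - e_\xi = (1 - e_\eta)(1 - e_\xi)$, so
\begin{equation}
\label{eq:nested}
e_\eta R \subseteq e_\xi R, \qquad (1 - e_\xi) R \subseteq (1 - e_\eta) R.
\end{equation}

The element $1 + e_0$ is invertible, with inverse $1 - \frac12 e_0$. Let $U$ be the group of units of $R$ generated by $W$, $2$, and $1 + e_0$. Let $D \cong U$ be the group of additive automorphisms $m \mapsto m d^{-1}$ of $R$, where $d \in U$. It preserves every right ideal of $R$ and commutes with left multiplication by $W$. In what follows, $D \times W$ acts on the additive group of $R$ in this way, the second factor acting by left multiplication.

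\begin{lemma}
\label{le:D}
The group $D$ is finitely generated, torsion-free, and solvable. For every $m \in R$, the additive group $m R$ is generated by the $D$-orbit of $m$.
\end{lemma}
\begin{proof}
Every element of $U$ has the form $f g$, where $g \in W$ and $f$ is a unit of $C$ with positive values. So $U$ has a torsion-free abelian normal subgroup with quotient $W$, and the first assertion follows from Lemma \ref{le:W}. The additive span of $U$ is a subring containing $W$, $\frac12$, and $e_0$, hence it is all of $R$. This gives the second assertion.
\end{proof}

Take two copies $R^+$ and $R^-$ of the additive group of $R$, and denote by $m^+$ and $m^-$ the copies of $m \in R$. For $\xi \in \Omega$ put
$$M^+_\xi = (e_\xi R)^+ \leqslant R^+, \qquad M^-_\xi = ((1 - e_\xi) R)^- \leqslant R^-.$$
Let $K$ be the quotient of the free product $R^+ * R^-$ by the relations
\begin{equation}
\label{eq:commute}
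[M^-_\xi, M^+_\eta] = 1 \quad \text{for all } \xi, \eta \in \Omega \text{ with } \xi < \eta.
\end{equation}
It is important that the inequality is strict. The natural homomorphism $K \to R^+ \times R^-$ shows that $R^+$ and $R^-$ embed into $K$. By \eqref{eq:translate}, the action of $D \times W$ on $R^+ * R^-$ preserves the set of relations \eqref{eq:commute}, so we can form
$$\Pi = K \rtimes (D \times W).$$

\begin{lemma}
\label{le:recursive}
The group $\Pi$ is finitely generated and recursively presented.
\end{lemma}
\begin{proof}
By Lemma \ref{le:D}, $\Pi$ is generated by $D$, $W$, and the copies $1^+, 1^-$ of the identity element of the ring $R$. So it is finitely generated.

The elements of $W$, $\Omega$, $R$, and $D$ can be effectively enumerated. Equality and all the operations involved are computable, since this is so in $\Lambda$ and $W$ and we have an explicit basis of $C$. Present $\Pi$ by taking all elements of $R^+$, $R^-$, and $D \times W$ as generators. As relations take the multiplication tables of these three groups, the relations describing the action, and \eqref{eq:commute}. This presentation is recursively enumerable. Hence so is the set of words in a fixed finite generating set which are trivial in $\Pi$.
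\end{proof}

\begin{lemma}
\label{le:free}
The elements $e_0^+ \in M^+_0$ and $(1 - e_0)^- \in M^-_0$ generate a free subgroup of $K$ of rank two.
\end{lemma}
\begin{proof}
By \eqref{eq:nested}, the unions
$$I^+ = \bigcup_{\eta > 0} M^+_\eta, \qquad I^- = \bigcup_{\xi < 0} M^-_\xi$$
are subgroups of $R^+$ and $R^-$. If $\xi < \eta$, then $\xi < 0$ or $\eta > 0$. So all the relations \eqref{eq:commute} hold in $(R^+/I^+) * (R^-/I^-)$, and this free product is a quotient of $K$. It remains to check that our two elements have infinite order in their respective factors.

If $n e_0 \in e_\eta R$ with $n \in \Z$ and $\eta > 0$, then $n (1 - e_\eta) e_0 = 0$. Evaluating this function at $0$ gives $n = 0$. If $n (1 - e_0) \in (1 - e_\xi) R$ with $\xi < 0$, then $n e_\xi (1 - e_0) = 0$, and evaluating at $\xi$ gives $n = 0$.
\end{proof}

The rest of the paper uses only the following consequence of this construction.

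\begin{prop}
\label{pr:H}
There exist a finitely presented group $H$ with property FA containing $W$, and finitely generated subgroups $A^+, A^- \leqslant H$, such that
\begin{enumerate}
\item[(i)] $g A^+ g^{-1} \leqslant A^+$ and $g^{-1} A^- g \leqslant A^-$ for every positive $g \in W$,
\item[(ii)] $\rho$ normalizes both $A^+$ and $A^-$,
\item[(iii)] $\langle A^+, g^{-1} A^- g \rangle$ is torsion-free and solvable for every positive $g \in W$,
\item[(iv)] $\langle A^+, A^- \rangle$ is not small.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemmas \ref{le:embedding} and \ref{le:recursive}, $\Pi$ embeds into a finitely presented group $H$ with property FA. Put $A^\pm = M^\pm_0 \rtimes D \leqslant \Pi$. These groups are finitely generated by Lemma \ref{le:D}. By \eqref{eq:translate}, for every $g \in W$ we have
$$g A^\pm g^{-1} = M^\pm_{g(0)} \rtimes D.$$
Now (i) follows from \eqref{eq:nested}, and (ii) follows from $\rho(0) = 0$.

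Let $g$ be positive and put $\xi = g^{-1}(0) < 0$. The subgroups $M^+_0$ and $M^-_\xi$ commute by \eqref{eq:commute}, and they intersect trivially, as one sees in $R^+ \times R^-$. Hence
$$\langle A^+, g^{-1} A^- g \rangle = (M^+_0 \times M^-_\xi) \rtimes D,$$
and (iii) follows from Lemma \ref{le:D}. Finally, (iv) follows from Lemma \ref{le:free}.
\end{proof}

\subsection{Proof of the main theorem}
\label{subs:main}

We repeat the statement for convenience.

\begin{theorem}
\label{th:main}
There exist a finitely presented group $G$ and a chain of subgroups
$$G = G_0 > G_1 > G_2 > \cdots,$$
all isomorphic to $G$, such that for every $k \geqslant 0$
\begin{enumerate}
\item[(a)] $G_k$ is an HNN extension of $G_{k+1}$ with one stable letter, whose associated subgroups are finitely generated, torsion-free, and solvable,
\item[(b)] whenever $G_k$ acts on a tree with small edge stabilizers, $G_{k+1}$ fixes a vertex.
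\end{enumerate}
Moreover, $G$ is not strongly accessible over any class $\A$ of small groups which contains all solvable groups.
\end{theorem}

Fix $H$, $A^+$, and $A^-$ as in Proposition \ref{pr:H}. For $w \in F$ we regard $\bar w$ as an element of $H$, so $w$ and $\bar w$ lie in different factors of $H * F$. For a positive $w \in F$ consider two families of relations:
\begin{align*}
P(w): &\qquad w\, h\, w^{-1} = \bar w\, h\, \bar w^{-1} \quad \text{for all } h \in A^+, \\
Q(w): &\qquad w^{-1} h\, w = \bar w^{-1} h\, \bar w \quad \text{for all } h \in A^-.
\end{align*}
Put
\begin{align*}
\Rel_0 &= \{P(a), P(b), P(u), Q(a), Q(b), Q(v)\}, \\
\Rel_1 &= \{P(a_1), P(b_1), P(u_1), Q(a_1), Q(b_1), Q(v_1)\},
\end{align*}
and define
$$G = \langle H * F \mid \Rel_0 \rangle, \qquad G_1 = \langle H * F_1 \mid \Rel_1 \rangle.$$
It is enough to impose each family for $h$ in a finite generating set of $A^+$ or $A^-$. So $G$ is finitely presented. The identity map of $H$ together with $w \mapsto \bar w$ defines retractions of $G$ and $G_1$ onto $H$, so $H$ embeds into both groups. For the moment $G_1$ is an abstract group; it is identified with a subgroup of $G$ in Lemma \ref{le:HNN}.

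\begin{lemma}
\label{le:iso}
There is an isomorphism $\Phi : G \to G_1$ with $\Phi(H) = H$.
\end{lemma}
\begin{proof}
Consider the isomorphism $H * F \to H * F_1$ given by $a \mapsto a_1$, $b \mapsto b_1$, and $h \mapsto \rho h \rho^{-1}$ for $h \in H$. By \eqref{eq:rho} and Proposition \ref{pr:H}(ii), it takes $\Rel_0$ onto $\Rel_1$.
\end{proof}

The next lemma says that both families pass to products, that $P$ allows one to cancel a left factor, and that $Q$ allows one to cancel a right factor.

\begin{lemma}
\label{le:rules}
Let $w, z \in F$ be positive. The following statements hold in every quotient of $H * F$.
\begin{enumerate}
\item If $P(w)$ holds, then $P(wz)$ is equivalent to $P(z)$.
\item If $Q(z)$ holds, then $Q(wz)$ is equivalent to $Q(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h \in A^+$. By Proposition \ref{pr:H}(i), $\bar z h \bar z^{-1} \in A^+$, so $P(w)$ gives
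$$\bar w \bar z\, h\, \bar z^{-1} \bar w^{-1} = w (\bar z h \bar z^{-1}) w^{-1}.$$
This element equals $w z h z^{-1} w^{-1}$ if and only if $z h z^{-1} = \bar z h \bar z^{-1}$, which proves (1).

Let $h \in A^-$. Then $\bar w^{-1} h \bar w \in A^-$, so $Q(z)$ gives
$$\bar z^{-1} \bar w^{-1} h\, \bar w \bar z = z^{-1} (\bar w^{-1} h \bar w) z.$$
This element equals $z^{-1} w^{-1} h w z$ if and only if $w^{-1} h w = \bar w^{-1} h \bar w$, which proves (2).
\end{proof}

\begin{lemma}
\label{le:equivalent}
A quotient of $H * F$ satisfies $\Rel_0$ if and only if it satisfies $\Rel_1$, $P(a)$, and $Q(a)$.
\end{lemma}
\begin{proof}
All the factors in \eqref{eq:left} and \eqref{eq:right} are positive by Lemma \ref{le:words}, so Lemma \ref{le:rules} applies to them.

Assume $\Rel_0$. From $a = b \cdot a_1$ we get $P(a_1)$, and from $a = u \cdot b_1$ we get $P(b_1)$. Then $P(b_1 b)$ holds, and $u = (b_1 b) \cdot u_1$ gives $P(u_1)$. In the same way, $b = b_1 \cdot a$ gives $Q(b_1)$, and $b = a_1 \cdot v$ gives $Q(a_1)$. Then $Q(a a_1)$ holds, and $v = v_1 \cdot (a a_1)$ gives $Q(v_1)$. The relations $P(a)$ and $Q(a)$ are part of $\Rel_0$.

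Conversely, assume $\Rel_1$, $P(a)$, and $Q(a)$. Since $b = b_1 a$, both $P(b)$ and $Q(b)$ hold. Now $P(u)$ follows from $u = b_1 b u_1$, and $Q(v)$ follows from $v = v_1 a a_1$.
\end{proof}

Next we describe the associated subgroups. Put
$$B = \langle A^+, \alpha^{-1} A^- \alpha \rangle, \qquad B' = \alpha B \alpha^{-1} = \langle \alpha A^+ \alpha^{-1}, A^- \rangle,$$
and consider the subgroups $E = \langle B, a_1 \rangle$ and $E' = \langle B', b_1 \rangle$ of $G_1$.

\begin{lemma}
\label{le:edge}
The group $E$ is finitely generated, torsion-free, and solvable. There is an isomorphism $\theta : E \to E'$ such that $\theta(a_1) = b_1^{-1}$ and $\theta(h) = \alpha h \alpha^{-1}$ for $h \in B$.
\end{lemma}
\begin{proof}
Write $\alpha_1 = \bar a_1 = \beta^{-1} \alpha$ and $\beta_1 = \bar b_1 = \beta \alpha^{-1}$. These elements are positive and satisfy $\alpha \alpha_1 \alpha^{-1} = \beta_1^{-1}$. By Proposition \ref{pr:H}(i), we have $\alpha_1 A^+ \alpha_1^{-1} \leqslant A^+$ and
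\begin{equation}
\label{eq:minus}
\alpha_1 (\alpha^{-1} A^- \alpha) \alpha_1^{-1} = \alpha^{-1} (\beta_1^{-1} A^- \beta_1) \alpha \leqslant \alpha^{-1} A^- \alpha \leqslant A^-,
\end{equation}
\begin{equation}
\label{eq:plus}
\beta_1^{-1} (\alpha A^+ \alpha^{-1}) \beta_1 = \alpha (\alpha_1 A^+ \alpha_1^{-1}) \alpha^{-1} \leqslant \alpha A^+ \alpha^{-1} \leqslant A^+.
\end{equation}
In particular, $\psi(h) = \alpha_1 h \alpha_1^{-1}$ is an injective endomorphism of $B$. Form the ascending HNN extension
$$\widehat E = \langle B, s \mid s h s^{-1} = \psi(h),\ h \in B \rangle.$$
The group $B$ is finitely generated, and it is torsion-free and solvable by Proposition \ref{pr:H}(iii). The normal closure of $B$ in $\widehat E$ is an ascending union of copies of $B$, and the quotient is $\Z$. So $\widehat E$ has the same three properties. We show that both $E$ and $E'$ are copies of $\widehat E$.

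We claim that in $G_1$
\begin{equation}
\label{eq:conj}
a_1 h a_1^{-1} = \alpha_1 h \alpha_1^{-1} \ \ (h \in B), \qquad b_1^{-1} h b_1 = \beta_1^{-1} h \beta_1 \ \ (h \in B').
\end{equation}
It suffices to check this on generators. For $h \in A^+$ the first equality is $P(a_1)$. If $h \in \alpha^{-1} A^- \alpha$, then $h' = \alpha_1 h \alpha_1^{-1}$ lies in $A^-$ by \eqref{eq:minus}, and $Q(a_1)$ gives $a_1^{-1} h' a_1 = h$, as required. For $h \in A^-$ the second equality is $Q(b_1)$. If $h \in \alpha A^+ \alpha^{-1}$, then $h' = \beta_1^{-1} h \beta_1$ lies in $A^+$ by \eqref{eq:plus}, and $P(b_1)$ gives $b_1 h' b_1^{-1} = h$. This proves the claim.

By \eqref{eq:conj} and the equality $\beta_1^{-1} \alpha = \alpha \alpha_1$, there are epimorphisms $\iota : \widehat E \to E$ and $\iota' : \widehat E \to E'$ with
$$\iota(s) = a_1, \quad \iota(h) = h, \qquad \iota'(s) = b_1^{-1}, \quad \iota'(h) = \alpha h \alpha^{-1} \qquad (h \in B).$$
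Every element of $\widehat E$ has the form $s^{-i} h s^j$ with $h \in B$ and $i, j \geqslant 0$. Suppose such an element lies in the kernel of $\iota$ or $\iota'$. Applying the homomorphism $G_1 \to F_1$ which kills $H$, we get $i = j$. Since $H$ embeds into $G_1$, it follows that $h = 1$. Hence both maps are isomorphisms, and we take $\theta = \iota' \circ \iota^{-1}$.
\end{proof}

\begin{lemma}
\label{le:HNN}
The natural homomorphism $G_1 \to G$ is injective, and
$$G = \langle G_1, a \mid a g a^{-1} = \theta(g),\ g \in E \rangle.$$
\end{lemma}
\begin{proof}
By Lemma \ref{le:edge}, the group on the right is an HNN extension of $G_1$ with stable letter $a$. It is enough to impose its relations for $g = a_1$, for $g \in A^+$, and for $g \in \alpha^{-1} A^- \alpha$. In these three cases they are $a a_1 a^{-1} = b_1^{-1}$, $P(a)$, and $Q(a)$, respectively. So, by \eqref{eq:F}, the HNN extension is the quotient of $H * F$ by $\Rel_1$, $P(a)$, and $Q(a)$. By Lemma \ref{le:equivalent}, this quotient is $G$.
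\end{proof}

From now on $G_1$ denotes the subgroup $\langle H, a_1, b_1 \rangle$ of $G$.

\begin{lemma}
\label{le:rigid}
If $G$ acts on a tree with small edge stabilizers, then $G_1$ fixes a vertex.
\end{lemma}
\begin{proof}
Since $H$ has property FA, it fixes a vertex $o$. Consider the length function $l(g) = d(o, g o)$ on $G$. We claim that
\begin{equation}
\label{eq:additive}
l(w z) = l(w) + l(z)
\end{equation}
whenever $w, z \in F$ are positive and $P(w)$, $Q(z)$ hold in $G$.

Indeed, $P(w)$ implies $w A^+ w^{-1} \leqslant H$. So $A^+$ fixes $w^{-1} o$, and hence the whole segment $[o, w^{-1} o]$. Similarly, $Q(z)$ implies $z^{-1} A^- z \leqslant H$, so $A^-$ fixes the segment $[o, z o]$. A common edge of these segments would be fixed by $\langle A^+, A^- \rangle$, which is impossible by Proposition \ref{pr:H}(iv). So the segments meet only at $o$, and
$$l(w z) = d(w^{-1} o, z o) = l(w) + l(z).$$

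By Lemma \ref{le:equivalent}, the relations $P(b)$, $Q(a_1)$, $P(b_1)$, and $Q(a)$ all hold in $G$. Applying \eqref{eq:additive} to $a = b \cdot a_1$ and $b = b_1 \cdot a$, we obtain
$$l(a) = l(b) + l(a_1), \qquad l(b) = l(b_1) + l(a).$$
Therefore $l(a_1) = l(b_1) = 0$, and $G_1$ fixes $o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemmas \ref{le:iso} and \ref{le:HNN}, we can view $\Phi$ as an injective endomorphism of $G$ whose image is the proper subgroup $G_1$. Put $G_k = \Phi^k(G)$. Then $\Phi^k$ is an isomorphism of $G$ onto $G_k$ which takes $G_1$ onto $G_{k+1}$. So the chain is strictly descending, (a) follows from Lemmas \ref{le:edge} and \ref{le:HNN}, and (b) follows from Lemma \ref{le:rigid}. Since $\Phi(H) = H$, every $G_k$ contains $H$.

Now suppose that $G$ has a finite complete hierarchy over $\A$. Let $L$ be a non-terminal group of this hierarchy which contains a conjugate of $G_k$. By (b), the corresponding conjugate of $G_{k+1}$ is elliptic in the given splitting of $L$. So one of the children of $L$ contains a conjugate of $G_{k+1}$. Starting at the root, we therefore reach a terminal group $L$ containing a conjugate of some $G_k$. After conjugating the hierarchy we may assume that $G_k \leqslant L$. Then $L$ contains $H$, which is not small, so $L \notin \A$.

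Since $G_k \leqslant L$, the group $L$ is not contained in $G_{k+1}$. Let $j$ be the largest index with $L \leqslant G_j$. Consider the action of $L$ on the Bass--Serre tree of the splitting of $G_j$ given by (a), and let $o$ be the vertex whose stabilizer in $G_j$ is $G_{j+1}$. The edge stabilizers are solvable, so $o$ is the only vertex fixed by $H$. By the choice of $j$, the group $L$ does not fix $o$. By Lemma \ref{le:splits}, $L$ has a non-trivial splitting over solvable subgroups, and hence over $\A$. This contradicts the completeness of the hierarchy.
\end{proof}

We finish with the consequence for JSJ decompositions. Following \cite{GL}, a splitting over $\A$ is {\em universally elliptic} if its edge stabilizers are elliptic in every splitting over $\A$. It is a {\em JSJ decomposition} if, in addition, its vertex stabilizers are elliptic in every universally elliptic splitting over $\A$.

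\begin{corollary}
\label{cor:jsj}
Let $\A$ be the class of solvable, amenable, or small groups. There is a one-ended finitely presented group $G$ such that every JSJ decomposition of $G$ over $\A$ is non-trivial and has a vertex group isomorphic to $G$. In particular, the JSJ hierarchy of $G$ over $\A$ is infinite.
\end{corollary}
\begin{proof}
Let $G$ be the group constructed above. By Lemma \ref{le:rigid}, all vertex and edge stabilizers of the splitting of Lemma \ref{le:HNN} are elliptic in every splitting over $\A$. So it is a JSJ decomposition. By definition, any other JSJ decomposition has the same elliptic subgroups, and in particular it is non-trivial. The group $G_1$ is not small, so it fixes only one vertex of the Bass--Serre tree of the HNN extension and is a maximal elliptic subgroup. Hence it is a vertex stabilizer in every JSJ decomposition.

Finally, consider a non-trivial splitting of $G$ over small subgroups, and let $o$ be the vertex fixed by $G_1$. Since $G = \langle G_1, a \rangle$, we have $a o \neq o$. By $Q(a)$, the infinite group $A^-$ fixes the segment $[o, a o]$. Thus $G$ has no non-trivial splitting over finite subgroups, and it is one-ended by Stallings' theorem on ends of groups.
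\end{proof}

\end{document}
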